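\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\U}{\mathcal U}
\newcommand{\DR}{\mathrm{DR}}

\title{The double ramification hierarchy and a sharp form of Diaz' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Diaz' bound $g-2$ for the dimension of a complete subvariety of $\M_g$ holds, in every characteristic, on the larger moduli space of curves of compact type without elliptic components. On this space the bound is attained for every $g\ge2$. More generally, a complete family of stable curves of dimension $g-2+k$ contains a curve for which the number of elliptic components plus twice the number of loops is at least $k$. This is optimal for $g\ge 2k+3$, and in positive characteristic for $g\ge k+2$. The proof combines one commutation relation of the double ramification hierarchy with the positivity of the theta divisor.
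\end{abstract}

\section{Introduction}

Integrable hierarchies have proved useful in the study of the moduli space $\M_g$ of smooth curves. Grushevsky and Krichever \cite{gk} used real-normalized differentials, which come from the Whitham hierarchy, to reprove the theorem of Diaz \cite{diaz} that a complete subvariety of $\M_g$ has dimension at most $g-2$. Later Buryak \cite{bu} built a hierarchy out of the double ramification cycles, which describe the condition that a divisor supported at the marked points is principal. The commutativity of its flows comes from relations among cycles on the moduli space \cite{bssz}. We use one such relation to find out which degenerations a large family of curves is forced to contain.

Diaz' theorem was extended to all characteristics by Looijenga \cite{loo}. It says that a complete $(g-1)$-dimensional subvariety of $\oM_g$ contains a singular curve, and it is not known to be sharp for any $g\ge4$. The known bounds that allow singular curves are larger. Graber and Vakil \cite[Prop.~5.10]{gv} obtained $g-1+s$ for curves with at most $s$ rational components. For the space $\M_g^{ct}$ of curves of compact type Diaz \cite{diaz2} obtained $2g-3$. Faber and van der Geer \cite{fg} showed that this value is attained in positive characteristic, and that any family attaining it contains a chain of $g$ elliptic curves. Over $\mathbb C$, Keel and Sadun \cite{ks} lowered it to $2g-4$ for $g\ge3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst} found the exact value $\lfloor 3g/2\rfloor-2$ over $\mathbb C$ for $g\le23$, and for $g\le 15$ they proved the bound $g-1$ for complete subvarieties of $\M_g^{ct}$ that meet $\M_g$.

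Let $\U_g$ be the open set of curves of compact type with no component of genus one, so that $\M_g\subset\U_g\subset\M_g^{ct}$. The usual induction over the boundary loses one dimension at each node, and on $\U_g$ it gives only the bound $3g/2-3$. Our main result (theorems \ref{main} and \ref{sharp}) is that nothing is lost: in every characteristic and for every $g\ge2$,
\begin{equation}\label{intro1}
 \max\{\dim X\mid X\subset\U_g\ \text{is a complete subvariety}\}=g-2 .
\end{equation}
Thus a complete family of dimension $g-1$ must contain a curve with a non-separating node or an elliptic component. For even $g$ the maximum is attained by a chain of curves of genus two whose points of attachment move freely.

From \eqref{intro1} we deduce a bound for all complete families. For a stable curve $C$ let $e(C)$ be the number of its components of geometric genus one, and let $b(C)$ be the first Betti number of its dual graph. Theorem \ref{general} says that every complete subvariety $X\subset\oM_{g,n}$ satisfies
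\begin{equation}\label{intro2}
 \dim X\le g-2+n+\max_{C\in X}\bigl(e(C)+2b(C)\bigr).
\end{equation}
For families with $e+2b\le k$ this is optimal when $g\ge2k+3$, and in positive characteristic when $g\ge k+2$. We do not lower the bound for $\M_g$ itself, nor show that it is attained there: for $g\ge4$ our extremal families in $\U_g$ consist of singular curves.

The proof of \eqref{intro1} does not use Diaz' theorem. We integrate a relation over a hypothetical complete $X\subset\U_g$ of dimension $g-1$. The result is an identity between symmetric polynomials in three variables, in which the boundary divisors contribute with non-negative coefficients. Two Taylor coefficients show that such an identity is impossible when genus one does not contribute. The main geometric step is to prove that curves with two or more nodes add no further terms.

\section{A relation of the double ramification hierarchy}

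We work over an algebraically closed field of any characteristic. Moduli spaces are stacks, and cycles have rational coefficients \cite{fulton,vistoli}. Subvarieties are irreducible.

We write $\pi$ for any map forgetting marked points. For $i+j=g$ and $S\subset\{1,\dots,n\}$ we have the gluing map
$$
 \xi_{i,S}:\oM_{i,|S|+1}\times\oM_{j,|S^c|+1}\longrightarrow\oM_{g,n},
$$
whenever both factors exist. We put $\delta_{i,S}=\xi_{i,S*}(1)$, and write $\xi_i$ if $n=0$. Sums over $(i,S)$ run over all such pairs, so that each divisor occurs twice. On $\oM_{g,n}$ we put $\kappa=\pi_*(\psi_{n+1}^2)$, and recall that $\pi_*(\psi_{n+1})=2g-2+n$. The classes $\psi_k$ are nef \cite{keel}, and $\kappa$ is ample on $\oM_g$ \cite{cornalba}.

A line bundle of relative degree zero on the universal curve over $\M^{ct}_{g,n}$ can be twisted by vertical divisors to a line bundle $L$ of degree zero on every component of every fiber. It then defines a section of the universal Jacobian. Let $\Theta$ be the symmetric theta class, trivialized along the zero section. Its pullback under this section is $-\frac12\pi_*(c_1(L)^2)$, see \cite{mb}. By the Hodge index theorem this class is nef on every complete subvariety of $\M^{ct}_{g,n}$.

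\begin{df}
For $a\in\mathbb Z^n$ with $\sum a_k=0$ put $a_S=\sum_{k\in S}a_k$, and
\begin{equation}\label{hain}
 \theta_g(a)=\frac12\sum_k a_k^2\psi_k-\frac14\sum_{(i,S)}a_S^2\,\delta_{i,S},
 \qquad \DR_g(a)=\frac{\theta_g(a)^g}{g!}.
\end{equation}
We also write $P_m(a)=\sum_k a_k^m$ for the power sums.
\end{df}

On $\M_{g,n}^{ct}$ the class $\theta_g(a)$ is the pullback of $\Theta$ under the section given by $\mathcal O(\sum a_kp_k)$; this is Hain's formula \cite{hain,gz}. Since $\Theta^{g+1}=0$ by \cite{dm}, and since the Jacobian of a reducible curve of compact type is a product, the following hold on compact type:
\begin{equation}\label{theta}
 \theta_g(a)^{g+1}=0,\qquad
 \xi_{i,S}^*\DR_g(a)=\DR_i(a|_S,-a_S)\times\DR_j(a|_{S^c},a_S).
\end{equation}
In the same way the line bundle $\omega(-(2g-2)p_1)$ gives a class
\begin{equation}\label{nu}
 \nu=2g(g-1)\psi_1-\tfrac12\pi^*\kappa+(\text{boundary divisors})
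\end{equation}
that is nef on complete subvarieties of $\M^{ct}_{g,1}$.

The following relation is a consequence of \cite{bssz}, and is a case of the relation behind the commutativity of Buryak's Hamiltonians \cite{bu}. We derive it from \eqref{theta} by extracting a coefficient, as in \cite{cgjz}, so that it is available in every characteristic.

\begin{prop}\label{relation}
In the Chow ring of $\M_{g,n}^{ct}$ we have
\begin{equation}\label{rel}
 \sum_{(i,S)}a_S\,(2j-1+|S^c|)\;
 \xi_{i,S*}\bigl(\kappa\,\DR_i(a|_S,-a_S)\times\DR_j(a|_{S^c},a_S)\bigr)=0 .
\end{equation}
\end{prop}
\begin{proof}
Add two marked points $x,y$ with weights $t,-t$. By \eqref{hain},
$$
 \theta_g(a,t,-t)=\pi^*\theta_g(a)-t\sum_{i,S}a_S\,\delta_{i,S\cup\{x\}}+O(t^2),
$$
where $0\le i\le g$, and $S$ runs over the non-empty proper subsets of $\{1,\dots,n\}$. The coefficient of $t$ in $\theta_g(a,t,-t)^{g+1}=0$ gives
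$$
 \pi^*\DR_g(a)\cdot\sum_{i,S} a_S\,\delta_{i,S\cup\{x\}}=0.
$$
Multiply by $\psi_x^2\psi_y$ and forget $x$ and $y$. A term with a factor $\oM_{0,3}$ vanishes, because $\psi_x$ or $\psi_y$ vanishes on that factor. In every other term $\psi_x^2$ pushes forward to $\kappa$ on the first factor, and $\psi_y$ to the number $2j-1+|S^c|$ on the second. Now apply the second formula of \eqref{theta}.
\end{proof}

We will compare this relation with the following elementary fact.

\begin{lem}\label{poly}
Let $r_2,\dots,r_{g-2}$ be non-negative numbers with $r_i=r_{g-i}$. Suppose that on the plane $a_1+a_2+a_3=0$ the polynomial
$$
 \sum_{i+j=g,\ i,j\ge2} r_i\,P_{2i}P_{2j+1}
$$
is a constant multiple of $P_{2g+1}$. Then all $r_i$ are zero.
\end{lem}
\begin{proof}
Put $u=2i-1$, $v=2j-1$ and
$$
 F_i=P_{2i}P_{2j+1}+P_{2j}P_{2i+1}-2P_{2g+1}
 =\sum_{k\ne l}a_k^{2i}a_l^{2j}(a_k+a_l)=-a_1a_2a_3\sum_{k\ne l}a_k^ua_l^v .
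$$
By the symmetry of the $r_i$ we have $\sum r_iF_i=c\,P_{2g+1}$ for some constant $c$. Substitute $a=(1,-x,-y)$ with $x=(1+s)/2$ and $y=(1-s)/2$. Then
$$
 F_i=xy\,(x^u+y^u+x^v+y^v-x^uy^v-x^vy^u).
$$
As a polynomial in $s$, $2^{u+v+1}F_i$ has constant term $2^u+2^v-1$, and its coefficient of $s^2$ is
\begin{equation}\label{coef}
 (2^v-1)\left(\binom u2-1\right)+(2^u-1)\left(\binom v2-1\right)+uv-1 .
\end{equation}
Both numbers are positive, since $u,v\ge3$. On the other hand $P_{2g+1}=1-x^{2g+1}-y^{2g+1}$ has a positive constant term and a negative coefficient of $s^2$. If some $r_i$ were positive, we would get both $c>0$ and $c<0$.
\end{proof}

\begin{rem}
For $u=1$ the number \eqref{coef} is negative. This is the reason for the special role of genus one.
\end{rem}

\section{Numerically interior cycles}

We now study cycles whose intersection numbers behave like those of a complete subvariety of $\M_h$, for $h\ge2$.

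\begin{df}
A cycle $Z$ on $\oM_h$ is \emph{numerically interior} if it is supported in $\M_h^{ct}$, and
$$
 \int_{\xi_i^*Z}\alpha\times\beta=0
$$
for all $0<i<h$ and all Chow classes $\alpha$ on $\oM_{i,1}$ and $\beta$ on $\oM_{h-i,1}$.
\end{df}

For any cycle $Z$ on $\oM_h$, functoriality of pullbacks gives
\begin{equation}\label{basechange}
 \xi_{i,S}^*\pi^*Z=(\pi\times\pi)^*\xi_i^*Z\quad(0<i<h),\qquad
 \xi_{0,S}^*\pi^*Z=[\oM_{0,|S|+1}]\times\pi^*Z ,
\end{equation}
and symmetrically for $i=h$. So if $Z$ is numerically interior and $0<i<h$, every external product of classes has integral zero over $\xi_{i,S}^*\pi^*Z$.

\begin{prop}\label{positive}
Let $Z$ be a non-zero effective numerically interior cycle of dimension $d$ on $\oM_h$. Then on $\oM_{h,2}$ we have
$$
 \int_{\pi^*Z}\theta_h(1,-1)^{d+2}>0 .
$$
\end{prop}
\begin{proof}
Under a gluing map each of the classes $\psi_k$, $\pi^*\kappa$, $\delta_{i,S}$ pulls back to a sum of classes coming from the two factors. Hence, when we integrate a polynomial in these classes over $\pi^*Z$, we may discard the $\delta_{i,S}$ with $0<i<h$. This replaces $2\theta_h(1,-1)$ by $\psi_1+\psi_2$. By nefness and the dilaton equation,
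$$
 \int_{\pi^*Z}(\psi_1+\psi_2)^{d+2}\ge\int_{\pi^*Z}\psi_1^{d+1}\psi_2=(2h-1)\int_{\pi^*Z}\psi_1^{d+1},
$$
where the last integral is taken on $\oM_{h,1}$. There \eqref{nu} lets us replace $4h(h-1)\psi_1$ by $2\nu+\pi^*\kappa$. As $\psi_1$, $\nu$ and $\pi^*\kappa$ are nef on the support of $\pi^*Z$, we get
$$
 (4h(h-1))^d\int_{\pi^*Z}\psi_1^{d+1}\ge\int_{\pi^*Z}\psi_1\,\pi^*\kappa^d=(2h-2)\int_Z\kappa^d>0 . \qedhere
$$
\end{proof}

\begin{df}
For a cycle $Z$ of dimension $h-2$ on $\oM_h$, supported in $\M_h^{ct}$, put
$$
 N(Z)=\int_{\pi^*Z}\DR_h(1,-1),\qquad
 A(Z;a)=\int_{\pi^*Z}\kappa\,\DR_h(a_1,a_2,a_3).
$$
\end{df}

If $Z$ is effective, then $N(Z)\ge0$ by nefness. The function $A(Z;a)$ is a symmetric homogeneous polynomial of degree $2h$ on the plane $a_1+a_2+a_3=0$.

\begin{prop}\label{threepoint}
If $Z$ is numerically interior of dimension $h-2$, then
$$
 A(Z;a)=h\,N(Z)\,P_{2h}(a).
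$$
\end{prop}
\begin{proof}
Integrate \eqref{rel}, for genus $h$ and $n=4$, over $\pi^*Z$. The terms with $0<i<h$ vanish. In the others the class on the genus zero factor must have top degree, by \eqref{basechange}. For $i=0$ this forces $|S|=3$, and $\int_{\oM_{0,4}}\kappa=1$. For $i=h$ it forces $|S^c|=2$. We obtain
$$
 \sum_{1\le k<l\le4}(a_k+a_l)\,A(Z;a_k,a_l,-a_k-a_l)=2h\,N(Z)\,P_{2h+1}(a_1,\dots,a_4).
$$
The polynomial $hN(Z)P_{2h}$ also solves this equation: the terms $(a_k+a_l)^{2h+1}$ cancel for complementary pairs, and $\sum_{l\ne k}(a_k+a_l)=2a_k$. Let $H(x,y)$ be the difference of the two solutions at $(x,y,-x-y)$. Then
\begin{equation}\label{homog}
 \sum_{k<l}(a_k+a_l)H(a_k,a_l)=0\qquad\text{if }a_1+a_2+a_3+a_4=0 .
\end{equation}
For $a_4=0$ this reads $H(1,0)P_{2h+1}(a_1,a_2,a_3)=0$, so $H(x,0)=0$. By symmetry and evenness $H(x,y)=H(x+y,-y)$, and differentiating at $y=0$ shows that $y^2$ divides $H$. Now \eqref{homog} for $a=(x,y,-x-y-t,t)$ becomes
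$$
 (x+y)H(x,y)-(x+t)H(x+t,y)-(y+t)H(x,y+t)=O(t^2).
$$
By Euler's formula the coefficient of $t$ on the left is $-(2h+2)H$. Hence $H=0$.
\end{proof}

\section{Curves without elliptic components, and Diaz' bound}

\begin{theo}\label{main}
For $g\ge2$, every complete subvariety of $\U_g$ has dimension at most $g-2$.
\end{theo}
\begin{proof}
We argue by induction, assuming the theorem for all genera $2\le h<g$. If it fails in genus $g$, then by cutting with ample divisors we find a complete $X\subset\U_g$ of dimension exactly $g-1$.

No curve in $X$ has a connected subcurve of genus one. For $2\le h<g$ let $W_h\subset\oM_h$ be the set of stabilizations of connected genus $h$ subcurves of curves in $X$. It is a finite union of projections of preimages of $X$ under gluing maps, so it is closed. It lies in $\U_h$, and thus $\dim W_h\le h-2$. Call an irreducible component of $W_h$ \emph{maximal} if its dimension is $h-2$.

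The generic curve of a maximal component has no rational components. Indeed, curves in $W_h$ that consist of a rational component and $r$ branches of genera $h_1,\dots,h_r$ depend on at most $r-3+\sum(h_s-1)=h-3$ parameters.

Let $i+j=g$. The set $\xi_i^{-1}(X)$ is empty if $i=1$ or $j=1$. Otherwise it lies in $\pi^{-1}W_i\times\pi^{-1}W_j$, which has dimension at most $g-2$. So $X$ is not contained in the boundary, and $\xi_i^*[X]$ is represented by an effective cycle $X_i$ of dimension $g-2$ with support $\xi_i^{-1}(X)$. Every component of $X_i$ is an irreducible component of $\pi^{-1}Y'\times\pi^{-1}Y''$, for some maximal components $Y'\subset W_i$ and $Y''\subset W_j$. This product may be reducible, since the generic curves of $Y'$ and $Y''$ may be reducible. We first show that the multiplicities do not depend on the component.

\begin{lem}\label{pullback}
There are numbers $m(Y',Y'')\ge0$ such that
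$$
 X_i=\sum_{Y',Y''}m(Y',Y'')\;\pi^*[Y']\times\pi^*[Y''],
$$
where the sum is over the maximal components of $W_i$ and $W_j$.
\end{lem}
\begin{proof}
The fibers of $\pi$ are reduced and connected. By symmetry it therefore suffices to show that the multiplicity of $X_i$, which may be zero, does not change when the marked point on the generic curve of $Y''$ crosses a node.

Take a geometric generic point $((C_1,y_1),C'')$ of a component of $\pi^{-1}Y'\times Y''$. Cut $C''$ at a node into $(C_2,y_2)$ and $(C_3,y_3)$, and let $g_s$ be the genus of $C_s$. The closure $R$ of the point $((C_s,y_s))_{s=1,2,3}$ in $\prod\oM_{g_s,1}$ has dimension
$$
 (i-1)+(j-2)=g-3=\sum_s(g_s-1),
$$
and it lies in $\prod\pi^{-1}W_{g_s}$. Hence $R$ is a product of components of the $\pi^{-1}W_{g_s}$, of dimensions $g_s-1$. The three pointed curves thus play symmetric roles, and none of them has a rational component.

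Let $C_s^\circ$ be the connected component of the smooth locus of $C_s$ containing $y_s$. For $\{r,s,t\}=\{1,2,3\}$ consider the pair formed by $(C_r,y_r)$ and by the curve $C_s\cup_{y_s=y_t}C_t$, marked at a generic point of $C_s^\circ$. This pair is the generic point of a subvariety of dimension $g-2$. Let $m_{rs}$ be the multiplicity of $X_{g_r}$ along it. We must show that $m_{12}=m_{13}$. We will prove
\begin{equation}\label{braid}
 m_{12}-m_{13}=m_{32}-m_{31}.
\end{equation}
This suffices, since \eqref{braid} and its cyclic permutations give
$$
 m_{12}-m_{13}=-(m_{31}-m_{32})=m_{23}-m_{21}=-(m_{12}-m_{13}).
$$

To prove \eqref{braid}, consider the map gluing three curves into a chain,
\begin{equation}\label{chain}
 \xi:M=\oM_{g_1,1}\times\oM_{g_2,2}\times\oM_{g_3,1}\longrightarrow\oM_g .
\end{equation}
Denote by $y$ and $y'$ the points of the middle curve that are glued to the first and to the third curve. Forgetting $y$ and $y'$ maps $\xi^{-1}(X)$ into $\pi^{-1}W_{g_1}\times W_{g_2}\times\pi^{-1}W_{g_3}$. The point $((C_1,y_1),C_2,(C_3,y_3))$ is a geometric generic point of a component of this set, and the fiber of $M$ over it contains $\Sigma=C_2^\circ\times C_2^\circ$ as an open subset. So the refined Gysin pullback $\xi^![X]\in A_{g-3}(\xi^{-1}X)$ restricts to a divisor class on the surface $\Sigma$.

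We compute this class modulo the fibers of the two projections of $\Sigma$. In this quotient the diagonal $D\subset\Sigma$ is non-zero: the smooth completion of $C_2^\circ$ has positive genus, and $D$ acts on its Jacobian as the identity, while the fibers act as zero.

Write $\xi=\xi_{g_1}\circ\iota$, where $\iota:M\to\oM_{g_1,1}\times\oM_{g_2+g_3,1}$ glues the last two curves. Then $\xi^![X]=\iota^!X_{g_1}$. \'Etale locally $\iota$ identifies $M$ with a smooth divisor $H$. Write locally $X_{g_1}=Z'+Z''$, where $Z'$ consists of the branches contained in $H$. The cycles $Z'$ and $Z''\cdot H$ patch to cycles on $M$. The normal cone that defines $\iota^!X_{g_1}$ is the sum of the normal bundle of $\iota$ over $Z''\cdot H$ and of its zero section over $Z'$. Therefore
\begin{equation}\label{excess}
 \xi^![X]=Z''\cdot H-(\psi_{y'}+\psi_{y_3})\cdot Z' .
\end{equation}
On $\Sigma$ the cycle $Z'$ is $m_{12}[\Sigma]$, the class $\psi_{y_3}$ is trivial, and $\psi_{y'}$ equals $D$ modulo fibers. So the second term of \eqref{excess} contributes $-m_{12}D$.

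For the first term, let $\rho:\oM_{g_1,1}\times\oM_{g_2+g_3,1}\to\oM_{g_1,1}\times\oM_{g_2+g_3}$ forget $y$. Each component of $X_{g_1}$ is a component of the preimage under $\rho$ of some subvariety of dimension $g-3$. At the image of a point of $\Sigma\setminus D$ the map $\rho$ is smooth, and both $H$ and $Z''$ are locally pulled back under $\rho$. Thus away from $D$ the cycle $Z''\cdot H$ consists of fibers $y'=\mathrm{const}$.

The generic point of $D$ is mapped by $\rho\circ\iota$ to the generic point of the image $V$ of $R$, and $\dim V=g-3$. So only components of $\rho^{-1}(V)$ contribute there. Locally $\rho$ is given by $z_2z_3=t$, where $t$ is the parameter smoothing the node $y_2=y_3$ and $z_s$ is a coordinate on $C_s$, and $H=\{z_3=0\}$. The branches $\{z_3=0\}$ and $\{z_2=0\}$ of $\rho^{-1}(V)$ occur in $X_{g_1}$ with multiplicities $m_{12}$ and $m_{13}$. The first lies in $H$, and the second meets $H$ transversally along $D$. So the first term of \eqref{excess} contributes $m_{13}D$.

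Altogether $\xi^![X]$ equals $(m_{13}-m_{12})D$ modulo fibers. Gluing the two nodes in the opposite order, we find that it also equals $(m_{31}-m_{32})D$. This proves \eqref{braid}.
\end{proof}

The next lemma removes the curves with two or more nodes from the computation.

\begin{lem}\label{interior}
For every class $\alpha$ of codimension $i-1$ on $\oM_{i,1}$, the cycle
$$
 Z_\alpha=\sum_{Y',Y''}m(Y',Y'')\left(\int_{\pi^*[Y']}\alpha\right)[Y'']
$$
on $\oM_j$ is numerically interior.
\end{lem}
\begin{proof}
Let $j=k+l$ with $k,l>0$. Let $\beta$ and $\gamma$ be homogeneous classes on $\oM_{k,1}$ and $\oM_{l,1}$ whose codimensions add up to $\dim\xi_k^*Z_\alpha=j-3$. Take the map \eqref{chain} for the genera $(i,k,l)$, and let $\pi_y$ forget $y$. Factoring $\xi$ through $\xi_i$, we get from lemma \ref{pullback} and \eqref{basechange}
$$
 \int_{\xi^*[X]}\alpha\times(\psi_y\,\pi_y^*\beta)\times\gamma=(2k-1)\int_{\xi_k^*Z_\alpha}\beta\times\gamma .
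$$
Factoring $\xi$ through $\xi_{i+k}$ instead shows that $\xi^*[X]$ is a sum of external products whose factor on $\oM_{l,1}$ has dimension $l-1$. So the integral on the right vanishes unless $\gamma$ has codimension $l-1$. Exchanging $(k,\beta)$ and $(l,\gamma)$, we see that it also vanishes unless $\beta$ has codimension $k-1$. These two conditions cannot both hold, because $(k-1)+(l-1)=j-2$.
\end{proof}

We can now finish the proof of the theorem. For $i,j\ge2$ put
$$
 c_i=\sum_{Y',Y''}m(Y',Y'')\,N(Y')\,N(Y''),
$$
so that $c_i=c_j\ge0$. The effective cycle $T_i=\sum m(Y',Y'')N(Y'')[Y']$ on $\oM_i$ satisfies $N(T_i)=c_i$. It is numerically interior, by lemma \ref{interior} with $i$ and $j$ exchanged and $\alpha=\pi_*\DR_j(1,-1)$. Hence $A(T_i;a)=i\,c_i\,P_{2i}(a)$ by proposition \ref{threepoint}.

Integrate \eqref{rel} with $n=3$ over $\pi^*[X]$, using \eqref{basechange}. For $i=0$ only $|S|=3$ could contribute, and then $a_S=0$. For $i=g$ only $|S|=1$ contributes, and these terms add up to $c\,P_{2g+1}(a)$, where $c=\int_{\pi^*[X]}\kappa\,\DR_g(1,-1)$. For $0<i<g$, lemma \ref{pullback} shows that on the first factor a class of codimension $i+1$ is integrated over cycles of dimension $i-1+|S|$. So $S$ is the complement of one point $k$, and the term equals $-2j\,a_k^{2j+1}A(T_i;a)$. The terms with $i=1$ or $j=1$ vanish. We arrive at the identity
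$$
 c\,P_{2g+1}=\sum_{i+j=g,\ i,j\ge2}2ij\,c_i\,P_{2i}P_{2j+1}.
$$
By lemma \ref{poly} all $c_i$ are zero.

Suppose that some $X_i$ is non-zero, and take for $\alpha$ a power of an ample class. Then $Z_\alpha$ is non-zero, effective and numerically interior, so $N(Z_\alpha)>0$ by proposition \ref{positive}. Thus $N(Y'')>0$ for some pair with $m(Y',Y'')>0$, which means that $T_i\ne0$. Proposition \ref{positive} then gives $c_i=N(T_i)>0$, a contradiction.

So all $X_i$ vanish, and $[X]$ itself is numerically interior. Proposition \ref{positive} with $d=g-1$ now gives $\int_{\pi^*[X]}\theta_g(1,-1)^{g+1}>0$, which contradicts \eqref{theta}.
\end{proof}

\section{Extension to all stable curves}

\begin{df}
The \emph{weight} of a stable pointed curve $C$ is $w(C)=e(C)+2b(C)$, where $e(C)$ is the number of irreducible components of geometric genus one, and $b(C)$ is the first Betti number of the dual graph.
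\end{df}

The weight is unchanged when marked points are forgotten. It is additive when two curves are glued at a point, and it grows by two when two points of one curve are glued. The locus $w=0$ in $\oM_g$ is $\U_g$.

\begin{theo}\label{general}
Every complete subvariety $X\subset\oM_{g,n}$ contains a curve $C$ with
$$
 w(C)\ge\dim X-(g-2+n).
$$
In particular, a complete subvariety of $\M_g^{ct}$ of dimension $g-2+k$ contains a curve with at least $k$ elliptic components.
\end{theo}
\begin{proof}
We use induction on $g$. For $g=0$ there is nothing to prove, and for $g=1$ we have $\dim X\le n$ and $w\ge1$. For $g\ge2$ we may forget the marked points and assume $n=0$.

The inductive hypothesis extends to products: if all $g_s<g$, a complete subvariety $Y\subset\prod\oM_{g_s,1}$ contains a point of total weight at least $\dim Y-\sum(g_s-1)$. To see this, apply the hypothesis to the image $Y_1$ of $Y$ in the first factor. The fiber over the resulting point has a component of dimension at least $\dim Y-\dim Y_1$, and we continue with that component.

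Suppose that $X$ contains a curve with a non-separating node. Then its preimage in $\oM_{g-1,2}$ has a component of dimension at least $\dim X-1$, which contains a curve of weight at least $\dim X-g$. Gluing the two points gives the required curve.

So assume that $X\subset\M_g^{ct}$. If $X\subset\U_g$, we are done by theorem \ref{main}. Otherwise, among all elliptic components of all curves in $X$, choose one with the smallest number $r$ of nodes. Let $g_1,\dots,g_r$ be the genera of the branches attached to it. The preimage of $X$ in
$$
 \oM_{1,r}\times\oM_{g_1,1}\times\dots\times\oM_{g_r,1}
$$
has a component $Y$ of dimension at least $\dim X-r$. On a singular curve in $\M^{ct}_{1,r}$ the elliptic component has fewer than $r$ special points. By the minimality of $r$, the image of $Y$ in $\oM_{1,r}$ therefore lies in $\M_{1,r}$. The coarse space of $\M_{1,r}$ is affine, so this image is a point. Hence the image of $Y$ in $\prod\oM_{g_s,1}$ has dimension $\dim Y$. It contains a point of total weight at least
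$$
 \dim X-r-\sum_s(g_s-1)=\dim X-g+1,
$$
and the elliptic component adds one to the weight.
\end{proof}

The examples that show sharpness use three known constructions: linear sections of the Satake compactification, the locus of $p$-rank zero \cite{fg}, and gluing of families, as in \cite{gmst}.

\begin{theo}\label{sharp}
Let $g\ge2$ and $k,n\ge0$. The maximal dimension of a complete subvariety of $\oM_{g,n}$ on which $w\le k$ is exactly $g-2+n+k$ in each of the following cases:
\begin{enumerate}
\item $k=0$;
\item $g\ge2k+3$;
\item the characteristic is positive and $g\ge k+2$.
\end{enumerate}
In the last case the maximum is attained in $\M_{g,n}^{ct}$.
\end{theo}
\begin{proof}
The upper bound is theorem \ref{general}. By taking preimages under $\pi$, it is enough to give examples for $n=0$. Call a pair $(h,k)$ with $h\ge2$ \emph{realized} if $\oM_h$ has a complete subvariety of dimension at least $h-2+k$ on which $w\le k$. If $Y$ and $Y'$ realize $(h,k)$ and $(h',k')$, then a component of $\xi_h(\pi^{-1}Y\times\pi^{-1}Y')$ realizes $(h+h',k+k')$. A point of $\M_2$ realizes $(2,0)$.

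Let $\tau$ be the morphism from $\oM_h$ to the Satake compactification of $\mathcal A_h$ that sends a curve to the Jacobian of its normalization \cite[Ch.~V]{fc}. The target is projective, and $\tau$ is injective on the points of $\M_h$. Let $V\subset\oM_h$ be closed, and let $B\subset V$ be the locus $w>k$. A general linear section of codimension $\dim\tau(B)+1$ misses $\tau(B)$. So $V\setminus B$ contains a complete subvariety of dimension at least
\begin{equation}\label{section}
 \dim\tau(V)-\dim\tau(B)-1 .
\end{equation}

First take $V=\oM_h$, and describe a curve by the list of the positive genera of the components of its normalization. The table shows the lists that give the largest pieces of $\tau(B)$.
$$
\begin{array}{c|c|c|c|c}
 (h,k)&\dim\tau(V)&\text{largest pieces}&\dim\tau(B)&\text{value of \eqref{section}}\\ \hline
 (3,0)&6&[2,1]&4&1\\
 (3,1)&6&[1,1,1],\ [2]&3&2\\
 (4,2)&9&[1,1,1,1],\ [2,1]&4&4
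\end{array}
$$
So these three pairs are realized. Sums of $(2,0)$ and $(3,0)$ give case 1. For case 2 take $\lfloor k/2\rfloor$ copies of $(4,2)$, and one copy of $(3,1)$ if $k$ is odd. Their total genus is at most $2k+1$. The remaining genus is at least two, and is supplied by case 1.

In characteristic $p>0$ let $V\subset\M_h^{ct}$ be the locus of stable curves of $p$-rank zero. It is complete and of pure dimension $2h-3$ \cite[Thm.~2.3]{fg}, and its analog in $\oM_{1,1}$ is finite. The same statement in lower genera shows that the singular curves in $V$ form a locus of dimension at most $2h-4$. Hence $\dim\tau(V)=2h-3$.

If $h=k+2$, the curves in $B$ have only rational and elliptic components, so $\tau(B)$ is finite. If $h=k+3$, they have in addition at most one component of genus two, so $\dim\tau(B)\le1$. In both cases \eqref{section} is at least $h-2+k$. Thus $(k+2,k)$ and $(k+3,k)$ are realized in compact type, and adding copies of $(2,0)$ gives case 3.
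\end{proof}

\begin{rem}
For $g\ge3$ neither of the two conditions defining $\U_g$ can be dropped from theorem \ref{main}. Gluing two moving points on the curves of an extremal family in $\U_{g-1}$ gives a complete family of dimension $g-1$ without elliptic components. On the other hand, linear sections give a complete curve in $\M_2^{ct}$ and a complete surface in $\M_3^{ct}$. Attaching curves of genus two to these gives complete families of compact type of dimension $g-1$.
\end{rem}

\begin{rem}
For $g\le4$ a curve of compact type with an elliptic component has an elliptic tail, so that $\U_g=\oM_g\setminus(\Delta_0\cup\Delta_1)$. We do not know whether the bound $g-2$ holds on the complement of these two divisors for $g\ge5$. The induction above does not apply there, since a subcurve of a curve without elliptic tails may have one.
\end{rem}

\end{document}
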